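\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\reff}{R_{\mathrm{eff}}}

\title[Random walk on critical oriented percolation]{Scaling limit for the random walk on critical oriented percolation clusters}
\author{Claude}
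\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simple random walk on a large critical cluster of sufficiently spread-out oriented percolation on $\Z^d\times\Z_+$ converges to the Brownian motion on the integrated super-Brownian excursion, for every $d\geq 6$. For a cluster of height $n$, the time scale is $n^3$ if $d>6$ and $n^3(\log n)^{-1/3}$ if $d=6$. The correction comes from the effective resistance, which in six dimensions is asymptotic to a constant times $n(\log n)^{-1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

De Gennes' ``ant in the labyrinth'' \cite{dG} is the simple random walk on a critical percolation cluster. Kesten \cite{Ke} proved that it is subdiffusive in the plane, and Kozma and Nachmias \cite{KN} found its exponents in high dimensions. Ben Arous, Cabezas and Fribergh proposed that its high-dimensional scaling limit is universal, and equal to the Brownian motion on the integrated super-Brownian excursion (BISE) constructed by Croydon \cite{Cr09}. They proved this for branching random walk \cite{BCFa,BCFb} and for lattice trees \cite{BCF}, and in \cite{BCF} they name percolation and oriented percolation as the goal of their program. High-dimensional percolation has now been treated by Cabezas, Croydon and Fribergh \cite{CCF}, building on Blanc-Renaudie and Hutchcroft \cite{BH}; see also \cite{CCHS}, and \cite{DMMY} for the plane. This article treats oriented percolation.

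The oriented model has a feature of its own. Its cluster is mean-field for $d>4$, but the walk ignores the orientation, and it sees loops that do not matter for directed connections. Barlow, J\'arai, Kumagai and Slade \cite{BJKS} proved that the spectral dimension is $4/3$ for $d>6$, and argued that $d=6$ is critical for the walk. For the space-time trace of branching random walk, J\'arai and Nachmias \cite{JN} showed that the resistance across $n$ generations is $O(n^{1-c})$ if $d\le5$. J\'arai and Mata L\'opez \cite{JM} showed that it is $O(n(\log n)^{-c})$, for some $c>0$, if $d=6$. We obtain the scaling limit for all $d\geq6$, together with the exact correction at $d=6$.

\subsection{Critical oriented percolation}

The bonds of $\Z^d\times\Z_+$ are the pairs $((x,t),(y,t+1))$ with $\|x-y\|_\infty\le L$. Under $\PP$ they are open independently with probability $p_c(2L+1)^{-d}$, where $p_c$ is the critical value. Let $\cC(u)$ be the set of vertices reached from $u$ by open directed paths, and let $\cC=\cC(o)$, where $o=(0,0)$. We view $\cC$, with the open bonds leaving its vertices, as an undirected graph. Let $(X_k)_{k\ge0}$ be the simple random walk on it started at $o$, and write $X_k=(Y_k,H_k)\in\Z^d\times\Z_+$. Let $\PP^h_n$ be $\PP$ conditioned on $\cC$ reaching time $hn$. Set
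\[
a_n=1\quad\text{if }d>6,\qquad a_n=(\log n)^{-1/3}\quad\text{if }d=6 .
\]

\begin{theorem}\label{main}
Fix $d\ge6$. There is $L_0(d)$ such that for every $L\ge L_0$ there are $C_1,C_2\in(0,\infty)$ with the following property. For each $h>0$, under the annealed law associated with $\PP^h_n$,
\[
\Bigl(n^{-1/2}Y_{\lfloor n^3a_nt\rfloor},\ n^{-1}H_{\lfloor n^3a_nt\rfloor}\Bigr)_{t\ge0}
\longrightarrow
\Bigl(C_1B^{h\text{-ISE}}_{C_2t},\ \bigl|B^{h\text{-CRT}}_{C_2t}\bigr|\Bigr)_{t\ge0}
\]
in distribution, uniformly on compact time intervals. Here $B^{h\text{-CRT}}$ is the Brownian motion on the continuum random tree conditioned to have height at least $h$, $|\cdot|$ is the distance to the root, and $B^{h\text{-ISE}}$ is the image of $B^{h\text{-CRT}}$ under the Brownian embedding.
\end{theorem}

We do not treat small $L$. Nor do we treat $d=5$, where \cite{JN} suggests that the limit is different.

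\subsection{The resistance, and the exponent $1/3$}

Theorem \ref{main} follows from the convergence of $\cC$ in the resistance metric (Theorem \ref{geo}). The main difficulty is the proportionality of resistance and distance, called condition $(R)$ in \cite{BCFa,BCF}. It is automatic for trees. For $d=6$ it holds only with a factor that tends to zero.

Here is an informal account of the case $d=6$. Two side branches leave a long path at times $0$ and $a$, and meet at time $s$. This happens at rate $w\,s^{-3}\,da\,ds$ per unit length of the path, where $w$ depends slowly on the scale. The resulting loop has length $2s$ and lowers the resistance by the equivalent of a length $a^2/(2s)$. So the resistance $r$ per unit length should obey $d\log r/d\log s=-w/6$. The number $w$ is proportional to the probability that a meeting of two branches is their first one. Earlier meetings occur at rate $w/2$ per unit of $\log s$, so $dw/d\log s=-w^2/2$. Hence $w\sim2/\log s$ and $r\asymp(\log s)^{-1/3}$. We prove discrete versions of both equations, with errors small enough to integrate them.

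Equations of this type are standard in the renormalization group at a marginal dimension. The closest rigorous results concern the range of a random walk in $\Z^4$: see Lawler \cite{La} for intersection probabilities, Shiraishi \cite{Sh} for the resistance, and Croydon and Shiraishi \cite{CS} for the walk on it. That meetings of side branches lower the resistance is the idea of \cite{BJKS,JN,JM}. The reduction to skeletons and cut-bonds follows \cite{BCFa}. Tree-graph bounds and vertex factors go back to Aizenman and Newman \cite{AN}; see \cite{BH} for unoriented percolation. We perform no new lace expansion.

\subsection{Organization of the paper}

Section \ref{s:limit} defines the limit and states the geometric theorem. Section \ref{s:paths} shows that lexicographically minimal open paths are mixing. Section \ref{s:skel} uses this to count skeletons with at most one cycle. Section \ref{s:meet} solves the equation for $w$, and Section \ref{s:res} the one for $r$. The main theorems are proved in Section \ref{s:proof}.

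\subsection{Notations}

The time coordinate of a vertex $u$ is $t(u)$. Vertices are ordered by time, and then lexicographically. Paths are directed unless we say otherwise. Let $\tau_t(x)=\PP[(x,t)\in\cC]$ and $\tau_t=\sum_x\tau_t(x)$, and let $\theta_t$ be the probability that $\cC$ reaches time $t$. Put $\beta=L^{-d}$.

Constants $c,C$ may depend on $d$ and $L$, except that a constant multiplying $\beta$ or $\sqrt\beta$ depends only on $d$. Thus $C\beta$ is small. When working at a scale $k$, we write $\oo$ for a quantity that is $O((\log k)^{-c})$ for some $c>0$.

We use the BK inequality, and the Harris inequality in the form
\begin{equation}\label{harris}
\PP[B\mid K]\le\PP[B]\qquad\text{for $B$ increasing and $K$ decreasing.}
\end{equation}
We also use the following fact. If $y_j\ge j^{-C}$ for large $j$ and $0<c\le1$, then
\begin{equation}\label{seq}
y_{j+1}\ge c\,y_j-o(y_{j-1})\quad\Longrightarrow\quad\liminf y_{j+1}/y_j\ge c .
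\end{equation}
Indeed $y_j\ge cy_{j-1}/2$ holds for infinitely many $j$, and once it holds for a large $j$ it persists.

\section{Brownian motion on the ISE}\label{s:limit}

Let $(\fT^h,d_{\fT^h})$ be the real tree coded by a standard Brownian excursion conditioned to reach height $h$, and let $\lambda_{\fT^h}$ be the image of Lebesgue measure. Given the tree, let $\phi:\fT^h\to\R^d$ be the tree-indexed standard Brownian motion vanishing at the root. Let $\mathcal E$ be the resistance form of the tree. Then $B^{h\text{-CRT}}$ is the diffusion of $\frac12\mathcal E$ on $L^2(\lambda_{\fT^h})$ started at the root, and $B^{h\text{-ISE}}=\phi(B^{h\text{-CRT}})$; see \cite{Cr09}. This definition does not need $\phi$ to be injective.

We recall some facts from \cite[Chapters III and IV]{LG}, rescaled to a branching rate $b>0$. Let $\mathbf N_b$ be the excursion measure of the Brownian tree with branching mechanism $bu^2/2$. Integrate $K$ points against the mass measure. The tree they span with the root then has the following measure: each rooted binary shape with $K$ labelled leaves has weight $b^{K-1}$, and its $2K-1$ edge lengths have Lebesgue measure. Moreover $\mathbf N_b[\text{height}>h]=2/(bh)$, and conditioning on this event gives $(\fT^h,d_{\fT^h},\frac b4\lambda_{\fT^h})$.

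Compact rooted measured metric spaces carrying a continuous map to $\R^{d+1}$ are compared in the spatial Gromov--Hausdorff--Prokhorov topology of \cite[Section 7]{Cr18}. Let $\reff$ be the effective resistance of $\cC$ with unit conductances, and $\mu$ its degree measure.

\begin{theorem}\label{geo}
In the setting of Theorem \ref{main} there are $\rho,\nu,\sigma\in(0,\infty)$ such that, under $\PP^h_n$,
\[
\Bigl(\cC,\ \frac{\reff}{\rho\,na_n},\ \frac{\mu}{\nu n^2},\ (x,t)\mapsto\Bigl(\frac x{\sigma\sqrt n},\frac tn\Bigr)\Bigr)
\longrightarrow\bigl(\fT^h,d_{\fT^h},\lambda_{\fT^h},(\phi,|\cdot|)\bigr)
\]
in distribution for this topology.
\end{theorem}

\section{Canonical paths}\label{s:paths}

\subsection{The input from the lace expansion}

\begin{proposition}\label{input}
For $d>4$ and $L$ large there are $A,V,\sigma,\delta>0$ such that, for $t\geq1$:
\begin{enumerate}
\item $\sum_x\tau_t(x)e^{i\xi\cdot x}=Ae^{-\sigma^2|\xi|^2t/2}+O(t^{-\delta})$, uniformly for $|\xi|^2t\le\delta\log t$;
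\item $\sup_x\tau_t(x)\le C\beta t^{-d/2}$;
\item $\sum_{x,y}\PP[(x,t),(y,t)\in\cC]=A^3Vt\,(1+O(t^{-\delta}))$;
\item $t\theta_t\to2/(AV)$.
\end{enumerate}
\end{proposition}

Items (1)--(3) are from \cite[Theorems 1.1 and 1.2]{HS}. Item (4) is from \cite{HHS}; see also \cite{HH}. Let $q_t$ be the centred Gaussian density with covariance $\sigma^2t\,\mathrm{Id}$. From now on $d\ge6$.

\subsection{The law of a canonical path}

Fix an order on the possible steps. A path is \emph{canonical} if it is the lexicographically smallest open path between its endpoints. Subpaths of canonical paths are canonical. So the canonical paths from $o$ form a spanning tree $\T$ of $\cC$.

For a path $\gamma$ and $i<j$, let $B_{ij}$ be the event that some open path leaves $\gamma$ at time $i$ by a smaller step and first returns to $\gamma$ at time $j$. Then $\gamma$ is canonical if and only if it is open and no $B_{ij}$ occurs. By \eqref{harris} and Proposition \ref{input}(2), for \emph{every} path $\gamma$ and every decreasing event $K$,
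\begin{equation}\label{detour}
\PP[B_{ij}\mid\gamma\text{ open},\ K]\le C\beta(j-i)^{-3}.
\end{equation}

Write $\omega(\gamma)=\PP[\gamma\text{ is canonical}]$. Summing over the paths from $o$ to $(x,T)$ gives $\tau_T(x)$. Let $Q_T$ be the law of a pair (path of duration $T$, configuration) obtained by picking $\gamma$ with probability $\omega(\gamma)/\tau_T$ and conditioning it to be canonical. The $j$-th \emph{layer} consists of the $j$-th step and of the states of the bonds between times $j-1$ and $j$, seen from $\gamma_{j-1}$. Thus $Q_T$ is the law of $T$ i.i.d.\ layers conditioned on the absence of all the $B_{ij}$.

Summing \eqref{detour} over the intervals containing a given time, we get for a concatenation
\begin{equation}\label{mult}
\omega(\gamma\gamma')=\omega(\gamma)\omega(\gamma')\chi(\gamma,\gamma'),\quad 1-C\beta\le\chi\le1,\qquad Q_{s+t}\le(1+C\beta)\,Q_s\otimes Q_t .
\end{equation}

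\begin{lemma}\label{tails}
For $a,t\ge1$,
\begin{align}
\sum_x\PP[\text{an open path from $o$ to $(x,t)$ reaches distance $a\sqrt t$}]&\le Ce^{-ca},\label{T1}\\
\PP[\text{$\cC$ reaches spatial distance $a\sqrt t$ by time $t$}]&\le Ce^{-ca}/t.\label{T2}
\end{align}
\end{lemma}

\begin{proof}
Under $Q_t$, the displacement divided by $\sqrt t$ is tight. By \eqref{mult}, given any initial part of the path, the law of the remaining $u$ steps is at most $2Q_u$. Ottaviani's argument gives $a_0$ with $Q_t[\max_j|\gamma_j|\ge a_0\sqrt t]\le1/10$ for all $t$. Iterating at successive exit times gives $\sum_{|x|\ge a\sqrt t}\tau_t(x)\le Ce^{-ca}$.

Suppose a path reaches distance $a\sqrt t$ at time $t'\le t$. We may assume that $a\sqrt t$ is large compared with $L$. Write $t'-1=\sum_{j\le J}c_j2^j$ with $c_j\in\{1,2\}$, and cut $[0,t'-1]$ accordingly into dyadic intervals of decreasing lengths. On one of them, of length $u$ say, the path moves by at least $ca(t/u)^{1/4}\sqrt u$. It then continues for at least $u$ more steps. The two quantities are therefore bounded by the dyadic sums $\sum_uC(t/u)e^{-ca(t/u)^{1/4}}$ and $\sum_uC(t/u)\theta_ue^{-ca(t/u)^{1/4}}$.
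\end{proof}

\subsection{Mixing}

\begin{lemma}\label{mix}
Condition $Q_T$ on the values of an arbitrary set of steps. The joint law of the layers up to $s$ and the layers after $s+h$ is within $Ch^{-1/2}$, in total variation, of a product measure. The first factor depends only on $s$, $h$ and the prescribed steps up to $s+h$. The second depends only on $T-s$, $h$ and the prescribed steps after $s$.
\end{lemma}

\begin{proof}
Let $g=\lceil h^{3/4}\rceil$ and $p=\lfloor h/g\rfloor$, and cut time at $s,s+g,\dots,s+pg$. Drop the constraints $B_{ij}$ with $j-i>g$ that cross a cut. By \eqref{detour} this changes the law by at most $Cp/g\le Ch^{-1/2}$.

Let $\pi_0,\dots,\pi_{p+1}$ be the laws of the successive blocks, each conditioned on its internal constraints. The new law has density proportional to $\prod_{i=0}^pK_i$ with respect to $\bigotimes\pi_i$, where $K_i$ is an indicator depending on blocks $i$ and $i+1$. By \eqref{detour}, $K_i$ has mean at least $1-C\beta$, and a product of $j$ consecutive $K_i$ has mean at least $(1-C\beta)^j$.

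View $K_i$ as an operator from $L^2(\pi_{i+1})$ to $L^2(\pi_i)$. Its first singular value is at most $1$. Its second is at most $C\sqrt\beta$, since it is that close to the constant kernel in Hilbert--Schmidt norm. The product of the two largest singular values is submultiplicative. Hence $K_1\cdots K_{p-1}$ is within $(C\sqrt\beta)^{p-1}$, in operator norm, of a nonnegative rank-one operator. Multiply by $K_0$ and $K_p$, which have Hilbert--Schmidt norm at most $1$, and normalize. The joint density of the two outer blocks is then within $C2^{-p}$ in $L^1$ of a product, whose factors have the stated dependence.
\end{proof}

It follows that the first layers, the last layers and the layers in the bulk have limiting laws as $T\to\infty$. The bulk limit $Q_\infty$ is stationary, and is within $Ch^{-1/2}$ of $Q_T$ on the layers at distance at least $h$ from both ends. Also $\chi(\gamma,\gamma')$ is, up to $O(h^{-1/2})$, a function of the $2h$ steps on each side of the junction. To see this, drop the $B_{ij}$ with $j-i>h$ and apply the lemma with all steps prescribed.

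\begin{lemma}\label{llt}
Let $\psi,\psi'\in[0,1]$ be functions of the first and of the last $T^{0.9}$ layers respectively. Uniformly in $\psi,\psi'$, in $x$, and in $|\xi|^2T\le C\log\log T$,
\begin{align}
Q_T[\psi\psi'e^{i\xi\cdot\gamma_T}]&=Q_T[\psi]Q_T[\psi']e^{-\sigma^2|\xi|^2T/2}+O(T^{-c}),\label{clt}\\
Q_T[\psi\psi';\gamma_T=x]&=Q_T[\psi]Q_T[\psi']q_T(x)+\oo\,T^{-d/2}.\label{lclt}
\end{align}
\end{lemma}

\begin{proof}
The first and last $2T^{0.9}$ steps contribute $O(T^{0.45})$ to the displacement. So \eqref{clt} follows from Lemma \ref{mix} and Proposition \ref{input}(1).

Let $\hat Q_T(\xi)=Q_T[e^{i\xi\cdot\gamma_T}]$. We claim that for $T$ large,
\begin{equation}\label{high}
|\hat Q_T(\xi)|\le1/4\qquad\text{for }\xi\in[-\pi,\pi]^d,\ |\xi|\ge C/\sqrt T.
\end{equation}
By \eqref{mult}, $|\hat Q_T|\le|\hat Q_s|+C\beta$ for $s\le T$. So it suffices to find $s\le T$ with $|\hat Q_s(\xi)|\le1/8$. For small $\xi$, take $s=\lceil C'|\xi|^{-2}\rceil$ and use Proposition \ref{input}(1). For $\xi$ bounded away from $0$, select $J$ widely spaced steps and condition on all the others. The selected steps are asymptotically independent by Lemma \ref{mix}, and by \eqref{mult} each takes every value with probability at least $c$. Hence $|\hat Q_s(\xi)|\le(1-c')^J+o(1)$ as $s\to\infty$, uniformly in such $\xi$. This proves \eqref{high}.

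Now cut the path into $J=\lceil\log\log T\rceil$ nearly equal segments and factor $\omega$ by \eqref{mult}. Replace each $\chi$, and also $Q_T[\psi\psi'\mid\gamma]$, by a function of the steps within $2T^{0.9}$ of the cuts and the ends. This changes the weight of each path by $O(T^{-c})\omega(\gamma)$, and so changes the left side of \eqref{lclt} by $O(T^{-c-d/2})$. Given those steps, the $J$ remaining parts are independent. Each has density $1+O(\beta)$ with respect to some $Q_{T'}$ with $T'\sim T/J$. Its characteristic function is at most $1/2$ in modulus for $|\xi|\ge C\sqrt{J/T}$, by \eqref{high}, and has squared $L^2$ norm $O((T/J)^{-d/2})$. These frequencies contribute $O(2^{-J}(T/J)^{-d/2})=\oo\,T^{-d/2}$ to the Fourier inversion. For the other frequencies use \eqref{clt}.
\end{proof}

\begin{lemma}\label{avg}
Let $\log k\le M\le k^{1/20}$, and let $\psi\in[0,1]$ be a function of $3k$ consecutive layers. Outside an event of probability smaller than every power of $1/k$, the following holds for each canonical path in $[-k^2,k^2]^d\times[0,k^2]$ of duration at least $kM^9$. The average of $\psi$ over the intervals $[jk,(j+3)k]$ that the path covers is $Q_\infty[\psi]+O(1/M)$.
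\end{lemma}

\begin{proof}
Call a stretch of duration $kM^5$ bad if its average differs from $Q_\infty[\psi]$ by more than $1/M$. By Lemma \ref{mix} and Chebyshev's inequality, this has $Q_{kM^5}$-probability $O(M^{-3})$. By \eqref{mult}, the probability that $M^3$ consecutive stretches include $M^2$ bad ones is at most $\binom{M^3}{M^2}(CM^{-3})^{M^2}\le(C/M^2)^{M^2}$. Take a union bound over the starting vertex of the $M^3$ stretches.
\end{proof}

\section{The skeletons of the cluster}\label{s:skel}

From now on $k$ is large and $M$ is an integer with $(\log k)^{10}\le M\le(\log k)^{C}$.

\subsection{Meetings and diagrams}

Let
\[
f(t)=\sum_x\PP[\cC(o)\text{ and }\cC(x,0)\text{ first meet at time }t],\qquad F(t)=\sum_{s=0}^tf(s).
\]
If two clusters first meet at time $t$, then so do the clusters of the vertices at time $t-s$ on two paths leading to the meeting point. The Markov property and BK give
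\begin{equation}\label{mono}
f(t)\le\tau_{t-s}^2f(s)\le Cf(s)\qquad(s\le t).
\end{equation}
Define the nonincreasing function
\[
\epsilon(k)=\min_{s\ge1}\Bigl(\frac{F(s)}s+\frac sk\Bigr)\quad\text{if }d=6,\qquad\epsilon(k)=k^{-1/2}\quad\text{if }d>6.
\]
Then $\epsilon(k/2)\le2\epsilon(k)$. For $d=6$, \eqref{mono} and the choice $s\asymp k/\sqrt M$ give
\begin{equation}\label{epsf}
cf(k)\le\epsilon(k)\le Cf(\lfloor k/M\rfloor)+CM^{-1/2}.
\end{equation}

We sometimes use a second root $(x,0)$. Then $\T$ denotes the forest of smallest open paths from the two roots, those from $o$ being ordered first.

\begin{definition}
A \emph{$k$-meeting} at $v$ is a pair of canonical paths of duration $k$, from $u$ and $u'$ to $v$, such that $v=\min(\cC(u)\cap\cC(u'))$ and both paths lie in $\T$ except possibly for their last bonds.
\end{definition}

A \emph{diagram} $\cD$ is made from one or two rooted binary trees with integer edge durations, whose roots have degree one and time $0$. Some pairs of leaves with equal times are glued, and the glued vertices are called \emph{contacts}. We require the result to be connected and to have at most one cycle. Let $\Lambda_\cD$ be the length of the cycle, with $\Lambda_\cD=1$ if there is none. Contacts are only used when $d=6$. Constants may depend on the number of edges.

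A \emph{skeleton} $S$ is an injective, time-preserving embedding of $\cD$ by lattice paths, with the first root at $o$ and the second root anywhere. It \emph{occurs} if $S$ without its contacts lies in $\T$, and the last $k$ steps into each contact form a $k$-meeting. Given that $S$ is open, this is a decreasing event. An occurring skeleton is determined by the positions of its roots, leaves and contacts, up to the choice of the last bonds at the contacts. Set
\[
Z(\cD)=\sum_S\PP[S\text{ occurs}].
\]
The \emph{weight} of an event is this sum restricted to the event, and $\PP_\cD$ is the weight divided by $Z(\cD)$.

The next lemma contains all the power counting that we need.

\begin{lemma}\label{count}
Subdivide $\cD$ into boundedly many segments. Give each segment of duration $t$ a translation-invariant kernel with mass $O(1)$ and supremum $O(t^{-d/2})$. The sum over all positions is then $O(\Lambda_\cD^{-d/2})$.

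Adding a further chain of such segments between two points costs an extra factor $O(\Lambda^{-d/2})$, where $\Lambda$ is the length of the chain plus the distance in $\cD$ between its ends. The chain may be a prescribed displacement of duration zero. Segments making up at most a tenth of each of the two cycles may carry arbitrary kernels, whose masses then multiply the bound.
\end{lemma}

\begin{proof}
For the first claim, use the supremum bound on the longest regular segment of the cycle and sum over the other displacements. For the second, close the chain by a geodesic of $\cD$. If at least half of this new cycle lies off the old one, use the supremum bound on a long segment there and on one of the old cycle. Otherwise, use it on a long segment of the common arc and on one of the complementary arc of the old cycle. The latter arc has length at least $\Lambda_\cD/2$. In both cases the two chosen displacements are determined by the others.
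\end{proof}

\subsection{Cutting a skeleton into pieces}

For the rest of this section, all durations are at least $kM$ and at most $O(k^{1.01})$. The part of $S$ within distance $k$ of a branch point or a contact is a \emph{node}. The remaining paths are \emph{trunks}. Nodes and trunks are the \emph{pieces}, and they touch at \emph{junctions}.

Each piece $P$ has its own constraint, of probability $\omega(P)$. For a trunk or a branch node, its paths must be canonical. For a contact node, its two paths must be canonical and $v=\min(\cC(u)\cap\cC(u'))$. Modulo translations, the sum of $\omega$ is $\tau_T$ for a trunk of duration $T$, is $O(1)$ for a branch node by BK, and is exactly $f(k)$ for a contact node.

Put $g=\lfloor k^{0.55}\rfloor$, $g'=k^{0.28}$ and $g''=k^{1/2}M^{1/4}$. Call $S$ \emph{separated} if:
\begin{enumerate}
\item no path of $S$ moves by more than $g'$ in $g$ or fewer steps;
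\item distinct vertices of $S$ with the same time, not in a common node, are more than $10g'$ apart;
\item after the initial time of a contact node and up to its final time, all other pieces stay at distance more than $2g''$ from it.
\end{enumerate}
A \emph{detour} is an open path between two vertices of $S$ that is otherwise disjoint from $S$. It is \emph{forbidden} if it contradicts the minimality required of a path of $S$. It is \emph{local} if it lasts at most $g$ steps and stays within $g'$ of its starting point.

Give the pieces independent configurations, each conditioned on the constraint of its piece. Let $J(S)$ be the probability that no local forbidden detour crosses a junction. Here a detour uses, on each side of the junction time, the configuration of the corresponding piece.

\begin{lemma}\label{cut}
The skeletons that are not separated contribute $O(M^{-1}\Lambda_\cD^{-3})$ to $Z(\cD)$, and also to $\sum_S\prod_P\omega(P)$. For separated $S$,
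\[
\PP[S\text{ occurs}]=\bigl(J(S)+O(1/M)\bigr)\prod_P\omega(P).
\]
\end{lemma}

\begin{proof}
By BK, both sums are bounded by products of two-point functions, to which Lemma \ref{count} applies. Failure of (1) is superpolynomially unlikely by Lemma \ref{tails}. The pairs in (2) are at distance at least $k$ in $\cD$, and $O(\Lambda)$ of them are at distance of order $\Lambda$. So failure of (2) costs a factor $Cg'^dk^{1-d/2}\le k^{-c}$. In (3), by \eqref{T1} we may assume that all paths concerned move by at most $g''$ during these $k$ steps. Then one of $O(1)$ specified points, at distance at least $kM$ from the contact in $\cD$, lies within $Cg''$ of it. This costs $Cg''^6(kM)^{-3}=CM^{-3/2}$.

Let $S$ be separated and open. Relax its constraints in two ways. Forbid only local detours, and at each contact forbid only those earlier meetings that are made by paths staying within $g''$ of the node. The relaxed event is decreasing. It implies the original one unless there is a nonlocal detour, or an open path from a contact node travels a distance $g''$ within time $k$. (If a path of $S$ fails to be minimal, its earliest failure gives a forbidden detour. A detour leaving a contact is nonlocal by separation.) By \eqref{harris} and \eqref{T2}, these exceptions have conditional probability at most
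\[
Ck^{1.01}\bigl(g^{-2}+e^{-cg'/\sqrt g}\bigr)+Ce^{-cM^{1/4}}=O(1/M).
\]
The same bound holds for each piece taken alone.

By separation, a relaxed constraint concerns either one piece or one junction. It depends only on bonds within $3g'$ of the pieces concerned, or within $g''$ of a contact node. These regions, each taken in the time range of its piece, are disjoint for distinct pieces. So the relaxed event has the same probability when the pieces use independent configurations. Restoring the full constraint of each piece proves the formula.
\end{proof}

\begin{proposition}\label{asym}
There is $c_k\in[f(k)/2,f(k)]$ with the following property. If $\cD$ has $e$ edges, $i$ branch points and $j$ contacts, then
\[
Z(\cD)=\begin{cases}A^eV^ic_k^j+O(1/M)&\text{if $\cD$ has no cycle,}\\
(1+\oo)A^eV^ic_k^j\,q_{\Lambda_\cD}(0)+O(M^{-1}\Lambda_\cD^{-3})&\text{otherwise.}\end{cases}
\]
If $j=0$, the displacements along the edges, divided by the square roots of the durations, converge under $\PP_\cD$ to independent Gaussians of covariance $\sigma^2\mathrm{Id}$.
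\end{proposition}

\begin{proof}
By Lemma \ref{cut} we may sum $J(S)\prod\omega(P)$ over all ways to assemble pieces, separated or not. Fix the nodes, modulo translations, and their configurations. A trunk of duration $T$ then carries the measure $\tau_TQ_T$, multiplied by indicators $\psi,\psi'$ of its first and last $g$ layers. The trunks are independent, except that the cycle must close.

If there is no cycle, \eqref{clt} shows that each trunk contributes $A\,Q[\psi]Q[\psi']+O(k^{-c})$, where $Q$ stands for the one-sided limit laws. Assign each factor $Q[\psi]$ to the adjacent node, and sum over that node and its configuration. This gives a constant $b_k$ for a branch node and a constant $c_k$ for a contact node. By \eqref{harris} and Proposition \ref{input}(2), $c_k\in[f(k)/2,f(k)]$. The Gaussian limit also follows from \eqref{clt}, since the nodes have negligible displacement.

If there is a cycle, discard the nodes of diameter more than $g''$, using \eqref{T1}. Apply \eqref{lclt} to the longest trunk of the cycle. Write the resulting Gaussian density as a Fourier integral, and apply \eqref{clt} to the other trunks. We get the same factors times $q_{\Lambda_\cD}(0)$, with an error $\oo\,\Lambda_\cD^{-3}$ that is uniform in the nodes. Summing over the nodes multiplies this error by $O(f(k)^j)$.

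It remains to identify $b_k$. Decompose Proposition \ref{input}(3), with $t=kM^2$, according to the branching time in $\T$. Times within $kM$ of $0$ or $t$ contribute $O(kM)$ by BK. Each other time contributes $A^3b_k+O(1/M)$. So $b_k=V+O(1/M)$.
\end{proof}

\subsection{Links}

A \emph{link} of $S$ consists of distinct vertices $x,y\in S$, its \emph{feet}, and two bond-disjoint open paths from $x$ and $y$ to a common vertex $z$, its \emph{arms}. The arms use no bond of $S$, and one of them may be trivial. The \emph{size} of the link is the sum of the durations of the arms and the distance from $x$ to $y$ in $S$. The link \emph{spans} the bonds of the undirected geodesics of $S$ from $x$ to $y$.

\begin{lemma}\label{link}
Fix a point of $\cD$ and $\Lambda\ge k$. Consider the links with size in $[\Lambda,2\Lambda]$ and a foot within distance $4\Lambda$ of that point.
\begin{enumerate}
\item Counted by their triples $(x,y,z)$, they have total weight $O(\Lambda_\cD^{-3})$. Those with an arm of duration at most $s$, where $s\geq1$, have weight $O(s\Lambda^{-1}\Lambda_\cD^{-3})$.
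\item The event that there is one has weight $O\bigl((\epsilon(k)^{j+1}+M^{-1})\Lambda_\cD^{-3}\bigr)$, where $j$ is the number of contacts.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(\Lambda^2)$ choices for the feet in $\cD$. There are $O(\Lambda)$ choices for $t(z)$, or $O(s)$ if an arm is short. So (1) follows from BK and Lemma \ref{count}, and so does (2) when $d>6$.

Let $d=6$, and let $s$ attain the minimum in $\epsilon(\Lambda)$. We may replace $k$ by $\lfloor ck\rfloor$, because the end of a $k$-meeting is a $\lfloor ck\rfloor$-meeting. The nodes are then a small fraction of each cycle. Discard the skeletons that are not separated, and bound $\PP[S\text{ occurs}]$ by $2\prod\omega(P)$. In Lemma \ref{count}, each contact node now gives a factor $O(\epsilon(k))$, by \eqref{epsf}. Given $S$, \eqref{harris} lets us bound the probability of a link in unconditioned percolation.

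Links with an arm shorter than $s$ give a factor $O(s/\Lambda)$ as above, and so do all links if $s\ge c\Lambda$. For the others, stop both arms at the last multiple of $s$ not exceeding $t(z)$. The clusters of the two vertices reached meet within time $s$. The probability of this, as a function of their difference, is a kernel of mass $F(s)$. There are $O(\Lambda^3/s)$ choices of feet and stopping time. The Markov property, BK and Lemma \ref{count} give a factor $O(F(s)/s)$.
\end{proof}

When $S$ is a single path $\gamma$, the longer arm has duration half the size. We can then put the supremum bound on that arm, and no averaging over $\gamma$ is needed. So for every $\gamma$, every bond of $\gamma$ and every $\Lambda\geq1$,
\begin{equation}\label{unif}
\PP[\text{a link with size in $[\Lambda,2\Lambda]$ spans this bond}\mid\gamma\text{ open}]\le\min\{C\beta,\ C\epsilon(\Lambda)\}.
\end{equation}
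The first constant does not depend on $L$, because \eqref{mult} and the boundedness of $(\tau_t)$ force $\tau_t\le1+C\beta$.

\section{The meeting rate in dimension six}\label{s:meet}

In this section $d=6$. Let $\kappa=(4\pi\sigma^2)^{-3}$, so that $q_{2s}(0)=\kappa s^{-3}$, and let $\alpha=A^2V^2\kappa/2$.

\begin{proposition}\label{rate}
We have $f(t)=(1+\oo)/(\alpha\log t)$ and $\epsilon(k)\asymp1/\log k$. Moreover
\begin{equation}\label{w}
w_k:=A^4V^2\kappa\,c_k=\frac{2+\oo}{\log k}.
\end{equation}
\end{proposition}

\begin{proof}
We use two diagrams, both with two roots. In $\cD_1$, two edges of duration $t$ end at a contact $v$. Write $N_t(k)=Z(\cD_1)$. It is nonincreasing in $k$, and
\begin{equation}\label{N}
N_t(t)=f(t),\qquad N_t(k)=A^2c_k+O(1/M)\quad\text{for }kM\le t\le k^{1.01}.
\end{equation}
The diagram $\cD_2(p,p',u)$ has in addition a contact at time $t-u$, reached by arms of durations $p$ and $p'$ that branch off the two edges. Its cycle has length $2s$, where $s=p+p'+u$. There are $s^2/2+O(s)$ triples with a given $s$. When all durations are at least $kM$, Proposition \ref{asym} gives
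\begin{equation}\label{D2}
Z(\cD_2)=\bigl((1+\oo)\,2\alpha(A^2c_k)^2+O(1/M)\bigr)s^{-3}.
\end{equation}

\medskip
\noindent{\it Step 1: $f(t)\ge c/\log t$.}
Until they meet, two clusters use disjoint bonds. So $F$ is unchanged if they are taken independent. Let $I_x$ be the number of common vertices, up to time $t$, of independent clusters of $o$ and $(x,0)$. Then $\sum_x\EE I_x=\sum_{s\le t}\tau_s^2\ge ct$. By BK and Lemma \ref{count} applied to $\cD_2$, we have $\sum_x\EE I_x^2\le Ct\sum_{s\le 2t}s^{-1}$. By Cauchy--Schwarz, $F(t)\ge ct/\log t$. Finally $F(t^2)\le Ct+Ct^2f(t)$ by \eqref{mono}.

\medskip
\noindent{\it Step 2: $f(t)\le C(\log t)^{-1/5}$.}
Take $M=\lceil\log t\rceil^{10}$ and $t^{0.995}\le k\le t/M^4$. For an occurrence of $\cD_1$, let $U$ be the number of its extensions to an occurrence of some $\cD_2$ with $p,p'\ge kM$, $u\ge1$ and $kM^2\le s\le2kM^2$. By \eqref{D2}, \eqref{mono} and Step 1, $U$ has total weight at least $cf(t)^2$.

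The total weight of $U^2$ is $O(\log M)$. Indeed, given one extension, any other one ends at a contact or gives a link of it, of size $O(kM^2)$, with one foot in each tree. It is determined by its endpoint $z$ up to $O(1)$ choices. If the size is less than $k$, both feet lie in one contact node. The minimality conditions of the two meetings then force $z$ to be that contact. For larger sizes, apply Lemma \ref{link}(1) at $O(\log M)$ dyadic scales.

So $\{U>0\}$ has weight at least $cf(t)^4/\log M$. On this event the meeting at $v$ is not a $3kM^2$-meeting. Hence
\[
N_t(k)-N_t(3kM^2)\ge cf(t)^4/\log M.
\]
Add this up over $c\log t/\log M$ successive values of $k$. Since $N_t$ is bounded, the claim follows.

\medskip
\noindent{\it Step 3: the expansion.}
Take $M=\lceil\log k\rceil^{10}$, and $t$ with $\lambda:=\log(t/k)\asymp(\log k)^{1/20}$. Write $N=A^2c_k$ and $\epsilon=\epsilon(k)$. We show that
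\begin{equation}\label{flow}
f(t)=N-\alpha N^2\lambda+\oo\,\epsilon^2\lambda .
\end{equation}

Let $v_0$ be the smallest common vertex of the two clusters. Call the pair of canonical paths from the roots to $v_0$ the \emph{first meeting}. If $t(v_0)\ge k$, it ends in a $k$-meeting. The difference $N_t(k)-f(t)$ is the weight of the occurrences $S$ of $\cD_1$ that are not the first meeting. For such an $S$, the first meeting follows each side of $S$ up to some point and then leaves $S$. This defines a link with one foot on each side. Its size is at least $k$. Otherwise both feet would lie in the contact node, so that $v_0=v$ and $S$ would be the first meeting.

By Lemma \ref{link}(2), sizes in $[k,2kM^2]$ or in $[t,4t]$ contribute $O(\epsilon^2\log M)$. By Lemma \ref{link}(1), the other links with an arm shorter than $kM$ contribute $O(1/M)$. What remains is the weight of the occurrences of $\cD_2$ with $p,p'\ge kM$ and $kM^2<s<t/2$ in which the additional contact is the first meeting. Those with $u=0$ are negligible. Without the last requirement, \eqref{D2} gives the total
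\[
(1+\oo)\,\alpha N^2\bigl(\lambda+O(\log M)\bigr)+O(\lambda/M).
\]
Suppose that $u\ge1$ and that the additional contact is not the first meeting. The argument above gives a link of the larger skeleton, of size at least $k$, with a foot in each tree. The geodesic between the feet passes through a contact. By Lemma \ref{link}(2) this has weight $O((\epsilon^3+M^{-1})\lambda s^{-3})$, which sums to $O(\epsilon^3\lambda^2)$. Steps 1 and 2 and \eqref{epsf} give $c/\log k\le\epsilon\le C(\log k)^{-1/5}$. So all the errors are $\oo\,\epsilon^2\lambda$, and \eqref{flow} follows.

\medskip
\noindent{\it Step 4: conclusion.}
By \eqref{flow}, \eqref{mono} and \eqref{epsf}, we have $f(kM^2)\ge cf(k)-\oo f(\lfloor k/M\rfloor)$. Apply \eqref{seq} to $y_j=f(k_j)$, where $k_{j+1}=k_jM(k_j)^2$. This gives $f(\lfloor k/M\rfloor)\le Cf(k)$, so $\epsilon\asymp f(k)\asymp N$. Now \eqref{flow} reads $1/f(t)=1/N+(\alpha+\oo)\lambda$. Use it for two values of $t$ with the same $k$:
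\[
\frac1{f(t')}-\frac1{f(t)}=(\alpha+\oo)\log\frac{t'}t\qquad\text{whenever }\log\frac{t'}t\asymp(\log t)^{1/20}.
\]
Summing gives $1/f(t)=(\alpha+\oo)\log t$. Then $N=(1+\oo)/(\alpha\log k)$, and $w_k=2\alpha N$.
\end{proof}

\section{The asymptotics of the resistance}\label{s:res}

We return to $d\ge6$. In this section $k$ and $M$ are powers of two.

For a canonical path $\gamma$, the \emph{slab} $[a,b]$ is the part of the graph $\cC(\gamma_a)$ up to time $b$. Let $R[a,b]$ be the resistance between $\gamma_a$ and $\gamma_b$ in the slab. By Rayleigh monotonicity and the triangle inequality it is subadditive. So
\[
r(k)=k^{-1}Q_\infty\bigl[R[0,k]\bigr]
\]
is nonincreasing along powers of two. The slabs $[jk,(j+1)k]$ are called \emph{$k$-slabs}. Our goal is the following.

\begin{proposition}\label{res}
There is $\rho\in(0,\infty)$ such that $r(k)\sim\rho\,a_k$.
\end{proposition}

Call a bond of $\gamma$ \emph{$k$-cut} if no link of $\gamma$ of size at most $2k$ spans it. This is a decreasing event, determined by the layers within distance $k$. Let $W(k)$ be its probability under $Q_\infty$. Such a bond is a cut-bond of its $k$-slab. The Harris inequality, \eqref{unif} and Proposition \ref{rate} give
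\begin{equation}\label{W}
r(k)\ge W(k)\ge\prod_{2^j\le2k}\bigl(1-\min\{C\beta,C\epsilon(2^j)\}\bigr)\ge
\begin{cases}c&\text{if }d>6,\\(\log k)^{-C}&\text{if }d=6.\end{cases}
\end{equation}
This proves Proposition \ref{res} for $d>6$.

Fix $C_0\ge10$ with $W(k)\ge(\log k)^{-C_0/4}$ for large $k$. Let $(\log k)^{C_0}\le M\le(\log k)^{2C_0}$, and set
\[
\ell=kM^9,\qquad m=kM^{11},\qquad\bar m=kM^{21},\qquad W=W(k).
\]
By Lemma \ref{avg}, the following event $\cG$ fails with superpolynomially small probability. Along every canonical path of duration $u\ge\ell$ in the box of that lemma:
\begin{itemize}
\item the number of $k$-cut bonds is $(1+O(M^{-1/2}))Wu$;
\item the resistances of the $k$-slabs add up to $(1+O(M^{-1/2}))r(k)u$;
\item if $u\ge kM^{20}$, those of the $m$-slabs add up to $(r(m)+O(M^{-1/2})r(k))u$.
\end{itemize}
Only polynomially many skeletons can occur, so the complement of $\cG$ is negligible under every $\PP_\cD$ below. On $\cG$, for $u\in\cC$ and $v\in\cC(u)$ with $t(v)\le k^{3/2}$,
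\begin{equation}\label{upper}
\reff(u,v)\le2r(k)\bigl(t(v)-t(u)\bigr)+\ell.
\end{equation}
This remains true if the graph is cut off at any time after $t(v)$.

\subsection{The resistance along an edge of a skeleton}

Let $\log(n/k)\le(\log k)^{1/2}$, and let $G$ be the part of $\cC$ up to time $n$. Let $\cD$ have one root, at most one contact, durations at least $\bar m$, and all its times at most $n$. Let $S$ be an occurrence of $\cD$. A bond of $S$ is \emph{clean} if no link contained in $G$ spans it.

Project each vertex of $G$ to the last vertex of $S$ on its canonical path. If the ends of an open bond outside $S$ have different projections, these are the feet of a link. Hence removing the clean bonds splits $G$ and $S$ in the same way. Each component $I$ of what is left of $S$ corresponds to the subgraph $G_I$ projecting onto it, and the $G_I$ are joined only by clean bonds.

\begin{lemma}\label{edge}
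Let $\gamma$ be a prescribed portion of an edge of $\cD$, of duration $u\ge\bar m$. Under $\PP_\cD$ there is a random variable $\zeta\ge0$, of mean $\oo\,u$, such that:
\begin{enumerate}
\item at most $W\zeta$ of the $k$-cut bonds of $\gamma$ are not clean, and every stretch of $\gamma$ without clean bonds has length $O(\zeta)$;
\item the part of $G$ between any two clean bonds of $\gamma$ at distance $u'$ has resistance $r(m)u'+O(r(k)\zeta)$.
\end{enumerate}
If $\cD$ is a single edge of duration $n$, its ends may replace the clean bonds in (2).
\end{lemma}

\begin{proof}
Let $\zeta_1$ be $W^{-1}$ times the number of $k$-cut bonds of $\gamma$ that are not clean. Bonds within $\ell$ of the ends of $\gamma$ contribute $O(\ell)$. A link of size at most $\ell$ that spans any other bond has both feet on $\gamma$. Condition on $S$, on its occurrence, and on the bond being $k$-cut. This conditioning is decreasing, so by \eqref{unif} such a link exists with probability $O(\epsilon(k)\log M)$.

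For larger links, cut $\gamma$ into stretches of length $\ell$. On $\cG$, each has at most $2W\ell$ bonds that are $k$-cut. By Lemma \ref{link}(2) and Propositions \ref{asym} and \ref{rate}, a larger link spans one of its bonds with probability $O(\epsilon(k)+M^{-1/2})\log(n/k)=\oo$. So $\zeta_1$ has mean $\oo\,u$.

Call a component $I$ of $\gamma$ minus its clean bonds \emph{long} if it has more than $\ell$ bonds. On $\cG$, the long components have total length at most $2\zeta_1$. Call any other component \emph{exceptional} if an open path, using no bond of $S$, leads from one of its vertices to the end of that vertex's $m$-slab. By \eqref{harris}, each slab contains on average at most $\sum_{j\le m}\theta_j\le C\log m$ such vertices. So the total length $\zeta_2$ of the exceptional components has mean $O(u\ell m^{-1}\log m)=O(u/M)$. Put
\[
\zeta=\zeta_1+\zeta_2/r(k)+uM^{-1/2}\quad\text{on }\cG,\qquad\zeta=nM\quad\text{off }\cG.
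\]
This has mean $\oo\,u$ and satisfies (1).

For (2), let $R$ be the resistance in question, and let $\Sigma$ be the sum of the resistances of the $m$-slabs lying between the two bonds. Since $kM^{20}\le u/M$, we have $\Sigma=r(m)u'+O(r(k)\zeta)$. These slabs start after the first clean bond and stop before the second, so they lie in the part of $G$ between them. Hence $R\le\Sigma+2m$.

Conversely, $R$ is the series sum of the clean bonds and the graphs $G_I$. If $I$ is neither long nor exceptional, then $G_I$ lies in its slab. The slabs can cross an exceptional $I$ at a cost $|I|$. They can cross a long $I$ at a cost $O(r(k)|I|)$, by using the $k$-slabs that they contain. So $\Sigma\le R+\zeta_2+O(r(k)\zeta_1)$.
\end{proof}

Apply the lemma to a single edge of duration $n$, a power of two. By \eqref{mult}, the restriction of $Q_\infty$ to $[0,n]$ is at most $CQ_n$. Therefore $r(n)\ge r(m)-\oo\,r(k)$. Take for $k,m,n$ three consecutive terms of a sequence $k_{j+1}=k_jM_j^{11}$, with $M_j$ the least admissible value at $k_j$. By \eqref{W} and \eqref{seq}, $r(k_{j+1})/r(k_j)\to1$. Since $r$ is monotone, for all admissible $k$ and $M$,
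\begin{equation}\label{slow}
r(k)\le Cr(m).
\end{equation}

\subsection{The effect of one loop}

\begin{lemma}\label{loop}
Let $d=6$, and let $n$ be a power of two with $\lambda:=\log(n/m)\asymp(\log m)^{1/4}$. Then
\[
Q_n\bigl[R[0,n]\bigr]=n\,r(m)\Bigl(1-\Bigl(\frac13+\oo\Bigr)\frac{\lambda}{\log m}\Bigr).
\]
\end{lemma}

\begin{proof}
Write $r=r(m)$. We work on $\cG$ and use \eqref{slow} freely. Let $\gamma$ be the path under $Q_n$, and let $\Sigma$ be the sum of the resistances of its $m$-slabs. By Lemma \ref{mix}, $Q_n[\Sigma]=nr+O(n/M)$. By \eqref{w}, we must show that $\Sigma-R[0,n]$ has mean $(1+\oo)\,nrw_k\lambda/6$.

\medskip
\noindent{\it Step 1: charging the deficit to loops.}
The clean bonds of $\gamma$ are its cut-bonds in $G$. So both $\Sigma$ and $R[0,n]$ split in series along them, and
\[
\Sigma-R[0,n]=\sum_ID(I),\qquad D(I)\ge0 .
\]
Here $D(I)$ is the total resistance across $I$ in the $m$-slabs, minus the resistance across $G_I$. By the proof of Lemma \ref{edge}, the components that are not long contribute $O(n/M)$ on average. For long $I$ we have $D(I)\le Cr|I|$. We share $D(I)$ equally among the $k$-cut bonds of $I$, so that each receives at most $Cr/W$.

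Let $e$ be such a bond. Let $\cC^-$ be the set of vertices reached from $o$ without using $e$, and let $\cC^+$ be the cluster of the upper end of $e$. Since $e$ is not a cut-bond, $v_e=\min(\cC^-\cap\cC^+)$ has time at most $n$. Take the smallest open path from $o$ to $v_e$ that avoids $e$, and the canonical path from the upper end of $e$ to $v_e$. The two sets are disjoint before time $t(v_e)$, so both paths lie in $\T$ except possibly for their last bonds. They leave $\gamma$ at times $i$ and $i+a$, and end at time $i+s$. They form a link $\cL(e)$ of size $2s>2k$ that spans $e$. We pass the share of $e$ on to $\cL(e)$.

Let $\cD(i,a,s)$ be the diagram formed by $\gamma$ and this link. Its five durations are $i$, $a$, $n-i-a$, $s$ and $s-a$. Call it \emph{regular} if they are all at least $\bar m$. In that case $\gamma\cup\cL(e)$ is an occurrence of it. Indeed, the vertices $k$ steps before $v_e$ on the two arms have their clusters inside $\cC^-$ and $\cC^+$.

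\medskip
\noindent{\it Step 2: irregular loops.}
Condition on $\gamma$ and on a given bond being $k$-cut. By \eqref{harris} and \eqref{unif}, a link with $k<s\le\bar mM$ spans the bond with probability $O(\epsilon(k)\log M)$. For larger $s$, irregularity means that one of $i$, $a$, $s-a$ is less than $\bar m$. At a dyadic scale $s$ there are $O(\bar ms^2)$ such triples spanning the bond, each of probability $O(s^{-3})$. These add up to $O(1/M)$. So the mean total charge of the irregular loops is $O(nr\epsilon(k)\log M)=\oo\,nrw_k\lambda$.

\medskip
\noindent{\it Step 3: regular loops.}
Let $\cD=\cD(i,a,s)$ be regular. We claim that under $\PP_\cD$ the loop receives a mean charge
\begin{equation}\label{charge}
r\Bigl(\frac{a^2}{2s}+\oo\,s\Bigr).
\end{equation}
The charge is always $O(rs)$, so events of probability $\oo$ may be ignored. In this step, ``clean'' refers to the skeleton $S$ of $\cD$.

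Apply Lemma \ref{edge} to the three edges of the cycle. Apply it also to the portions of the two other edges that lie within distance $s$ of the cycle. Let $\zeta$ be the sum of the five variables obtained; it has mean $\oo\,s$. With probability $1-\oo$, each of the five portions contains a clean bond.

At each branch point and at the contact, short together the near ends of the closest clean bonds. By \eqref{upper}, these vertices are at mutual resistance $O(r\zeta)$. Shorting two vertices changes any effective resistance by at most the resistance between them. After shorting, the cycle becomes two resistors in parallel, of values $ra+O(r\zeta)$ and $r(2s-a)+O(r\zeta)$. Let $I$ be the component from Step 1 that contains $\gamma[i,i+a]$. It has length $a+O(\zeta)$, and
\[
D(I)=ra-r\,\frac{a(2s-a)}{2s}+O(r\zeta)=\frac{ra^2}{2s}+O(r\zeta).
\]

It remains to see that almost all of $D(I)$ goes to this loop. By Lemma \ref{link}(2), with probability $1-\oo$ there is no link of $S$ of size at least $k$ with a geodesic through the contact $v$. Suppose so, and let $e$ be a clean $k$-cut bond of $\gamma[i,i+a]$. Then $v_e\le v$. If $\cL(e)$ is not the loop of $S$, its two paths leave $S$ and form a link of $S$ with feet on opposite sides of $e$. This link does not span $e$, so its geodesic passes through $v$, and its size is less than $k$. Both feet then lie in the $k$-meeting at $v$. This forces $v_e=v$ and identifies the two paths with those of $S$, a contradiction. Hence all but $O(W\zeta)$ of the $k$-cut bonds of $I$ charge this loop, which proves \eqref{charge}.

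\medskip
\noindent{\it Step 4: summation.}
By Proposition \ref{asym}, the $Q_n$-expected number of loops with parameters $(i,a,s)$ is $Z(\cD)/\tau_n=(1+\oo)w_ks^{-3}$. The mean total charge of the regular loops is therefore
\[
(1+\oo)\,rw_k\sum_{i,a,s}s^{-3}\Bigl(\frac{a^2}{2s}+\oo\,s\Bigr)
=(1+\oo)\,rw_k\Bigl(\sum_{s=\bar m}^n\frac{n-s}{6s}+O(n\log M)\Bigr).
\]
This equals $(1+\oo)\,nrw_k\lambda/6$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{res} for $d=6$]
Let $m<m'$ be powers of two with $\log(m'/m)\asymp(\log m)^{1/4}$, and let $n=m'^2/m$. Apply Lemma \ref{loop} to $(m,n)$ and to $(m',n)$. The left sides agree, so
\[
\log\frac{r(m')}{r(m)}=-\Bigl(\frac13+\oo\Bigr)\bigl(\log\log m'-\log\log m\bigr).
\]
Any two large powers of two can be joined by such steps to a common larger one. Since $\int^\infty(\log x)^{-c}\,d\log\log x<\infty$, the sequence $\log(r(m)(\log m)^{1/3})$ is Cauchy.
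\end{proof}

\section{Proof of the scaling limit}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{geo}]
Fix $T>h$, and take $k\asymp n/M^{22}$. By Proposition \ref{res}, $r(k)\sim r(m)\sim\rho a_n$. Let $G$ be the part of $\cC$ up to time $Tn$. By Proposition \ref{input}(4), $\PP^h_n[G\ne\cC]\to h/T$. So it suffices to study $G$ and then let $T\to\infty$. Until Step 4, each vertex has mass $n^{-2}$. Put $b=A^2V$.

\medskip
\noindent{\it Step 1: moments.}
Consider $K$-tuples of vertices of $G$, and the subtrees of $\T$ that they span with $o$. Call a tuple degenerate if this subtree is not binary with the $K$ vertices as its leaves, or if it has an edge shorter than $\eta n$. By BK, the expected number of degenerate tuples is $O(\eta n^{2K-1})$.

The other tuples are the occurrences of diagrams without contacts. By Proposition \ref{asym}, each shape and each choice of durations has weight $Ab^{K-1}+o(1)$, and the displacements are asymptotically independent Gaussians. Clean bonds are cut-bonds here. So Lemma \ref{edge} and \eqref{upper} show that, in $\PP_\cD$-probability, the resistances among the $K$ vertices and $o$ equal $\rho a_n$ times their distances in $\T$, up to $o(na_n)$.

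Compare this with Section \ref{s:limit}. For every $K\ge1$, the $K$-th moment measure of the rescaled resistances and positions under $n\PP$ converges weakly to that of the tree below height $T$ under $A\mathbf N_b$.

\medskip
\noindent{\it Step 2: conditioning.}
We argue as in \cite{HP}. Under the size-biased limit measure, the mass below height $T$ has an exponential moment. So the method of moments applies to the size-biased laws. It gives joint convergence, on $\{\text{mass}>\delta\}$, of the total mass and of the resistances and positions of any finite uniform sample. By Proposition \ref{input}(4),
\[
n\theta_{\lceil hn\rceil}\to\frac2{AVh}=A\,\mathbf N_b[\text{height}>h].
\]
A Brownian tree of height more than $h$ has positive mass both above and below height $h$. So survival to time $hn$ agrees with having mass more than $\delta$ on both sides of that time, up to an event of probability $o_\delta(1)/n$. The sampled data therefore converge under $\PP^h_n$ to their law under $\mathbf N_b[\,\cdot\mid\text{height}>h]$. We also obtain
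\begin{equation}\label{thin}
\lim_{\delta\to0}\limsup_{t\to\infty}\ t\,\PP[\cC\text{ reaches time $t$ and has at most $\delta t^2$ vertices up to then}]=0 .
\end{equation}

\medskip
\noindent{\it Step 3: the sample is dense.}
Fix a small $\eta$, and cut time into intervals of length $\eta n$. For $j\ge1$, group the vertices with times in $[j\eta n,(j+1)\eta n)$ into \emph{cells}, according to their ancestor $u$ in $\T$ at time $(j-1)\eta n$. The first interval is a single cell, with $u=o$. Under $\PP_n^h$, the number of nonempty cells has mean $O(T\eta^{-2})$.

Consider the sets formed by the first $2\eta n$ generations of the clusters $\cC(u)$. By \eqref{upper}, they all have resistance diameter $O(\eta na_n)$ with high probability. By the Markov property and \eqref{T2}, they all have spatial diameter $O(\eta^{1/4}\sqrt n)$, except with probability $O(T\eta^{-2}e^{-c\eta^{-1/4}})$. By the Markov property and \eqref{thin}, those that correspond to nonempty cells all have mass at least $\delta\eta^2$, except with probability $T\eta^{-2}o_\delta(1)$.

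The total mass is tight. So a large enough sample meets all of the latter sets with probability close to one. Every vertex is then close to a sampled vertex, both in rescaled resistance and in rescaled position. The same is true of the limit, which is compact with a measure of full support. With Step 2, this gives convergence in the spatial Gromov--Hausdorff--Prokhorov topology, with limiting measure $\frac b4\lambda_{\fT^h}$.

\medskip
\noindent{\it Step 4: the degree measure.}
The cell of a vertex is determined by the bonds before its time. Its number of open outgoing bonds is independent of these, with mean $p_c$ and bounded variance. Consider, for each cell, its number of open outgoing bonds minus $p_c$ times its number of vertices. By orthogonality, the sum of the squares of these differences has $\PP$-mean $O(Tn)$, hence $\PP_n^h$-mean $O(Tn^2)$. So all the differences are $o(n^2)$ in probability. The cells are small and their number is tight. Therefore $\mu$ may be replaced by $2p_c$ times the counting measure. This proves the theorem with $\nu=p_cA^2V/2$.
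\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use \cite[Theorem 7.2]{Cr18}. In the compact case it says the following. Suppose that random rooted resistance metric spaces, with finite measures of full support and continuous embeddings, converge in law in the spatial Gromov--Hausdorff--Prokhorov topology. Then the annealed laws of the embedded associated processes converge in the Skorokhod topology.

The process associated with the left side of Theorem \ref{geo} is the simple random walk with jump rate $\rho\nu n^3a_n$. The process associated with the right side is $(B^{h\text{-CRT}}_{2t})_{t\ge0}$. The limit is continuous, so the convergence is uniform on compact intervals. The law of large numbers removes the exponential holding times. This gives the theorem with $C_1=\sigma$ and $C_2=2/(\rho\nu)$.
\end{proof}

\end{document}
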